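\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Qb}{\overline{Q}}
\newcommand{\Nb}{\overline{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{The strong $W^{k,p}$-closure of diffeomorphisms among bi-Lipschitz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

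\begin{document}
\begin{abstract}
We study whether a bi-Lipschitz map of class $W^{k,p}$ is a strong limit of diffeomorphisms, which is a higher order form of the Ball--Evans problem. First, we prove that it always is in dimensions two and three, on any open set, with the same image and the same boundary values. Secondly, on a cube of dimension $n\ge5$, we prove that approximation with uniform bi-Lipschitz bounds is possible for all maps if and only if $(k-1)p\ge n$ or $\pi_{\lfloor (k-1)p\rfloor+1}(\TO)=0$. So it fails in $W^{2,2}$, holds in $W^{2,p}$ for $3\le p<6$, and for $6\le p<n$ is decided by the existence of exotic spheres. Finally, we show that maps which are smooth outside finitely many planes of codimension $\lfloor (k-1)p\rfloor+1$ are always dense.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notation and conventions}
We fix integers $n\ge2$, $k\ge1$ and an exponent $p\in[1,\infty)$, and we set
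\[m:=(k-1)p,\qquad \ell:=\lfloor m\rfloor .\]
Lengths in $\R^n$ are measured in the maximum norm $|\cdot|$. We write $Q(x,s):=\{y:|y-x|<s\}$ and $Q_s:=Q(0,s)$. The letters $C,c$ denote positive constants that may change from line to line.

An \emph{embedding} is a continuous injective map from an open subset of $\R^n$ into $\R^n$. It is an \emph{$L$-embedding} if every point has a neighbourhood on which it is $L$-bi-Lipschitz. An embedding is called \emph{smooth} near a set if it is a $C^\infty$ local diffeomorphism on a neighbourhood of that set.

Let $k\ge2$. By the Gagliardo--Nirenberg inequality, a Lipschitz map of class $W^{k,p}$ on a cube has its Hessian in $L^m$. For the same reason, if uniformly Lipschitz maps converge in $W^{k,p}$, their Hessians converge in $L^m$.

The space $\TO$ is the classifying space of smoothing theory. Its homotopy groups are finite, and
\begin{equation}\label{eq:groups}
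\pi_j(\TO)=0\quad(j=0,1,2,4),\qquad \pi_3(\TO)=\Z/2,\qquad \pi_j(\TO)=\Theta_j\quad(j\ge5),
\end{equation}
where $\Theta_j$ is the group of homotopy $j$-spheres \cite{KM63,KS77}. The class in degree three is the Kirby--Siebenmann invariant. For $5\le j\le12$, the group $\Theta_j$ is trivial exactly when $j=5,6,12$.

\subsection{Aim of the paper and earlier work}
Ball and Evans asked whether a Sobolev homeomorphism can be approximated in norm by diffeomorphisms (see \cite{Bal10}). The difficulty is that convolution does not preserve injectivity. For $k=1$ and $n=2$ the answer is positive \cite{IKO11,HP18}, and Daneri and Pratelli \cite{DP14} showed that bi-Lipschitz bounds can be retained. For $k=1$, $n\ge4$ and small $p$ there are counterexamples \cite{CHT18}. They rest on a Jacobian that changes sign, and so are far from bi-Lipschitz.

We are concerned with $k\ge2$, which is the setting of second gradient elasticity (see e.g.\ \cite{HK09}). If $m\ge n$, the gradient of a bi-Lipschitz $W^{k,p}$ map has vanishing mean oscillation and convolution works. Below this threshold, the closest result known to us is due to Campbell and Hencl \cite{CH21}. It approximates a planar $W^{2,1}$ homeomorphism outside a set of small measure. V\"ais\"al\"a \cite{Vai77} approximated bi-Lipschitz maps in dimension $n\le3$ by piecewise linear ones with controlled constants, but in the uniform norm. We know of no approximation theorem in the full norm for $k\ge2$ and $m<n$, even for bi-Lipschitz maps of the plane.

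We solve this problem for bi-Lipschitz maps in every dimension except four. We do not treat homeomorphisms with no bi-Lipschitz bound, nor the case $n=4$, $m<4$. The proofs also cover $k=1$, for which we claim no priority.

Our strategy is the one used by Caniato \cite{Can20} for vector fields with integer fluxes. There, a cubic grid is placed by averaging over translations, and a linear construction smooths the field on the good cubes. The bad cubes are negligible because each carries a fixed quantum, and on them the defect is pushed radially to the centre. This scheme descends from the work of Bethuel on manifold-valued maps \cite{Bet91}; see also \cite{HL03,BPVS15}. Here the field is $Df$. The quantum is the amount of second derivative needed to keep $f$ away from all affine maps, and the integer flux is replaced by an element of $\pi_{\ell+1}(\TO)$.

The step that does not carry over is the radial extension, which destroys injectivity. We replace it by Proposition \ref{P:bad}. The device used there of reducing a compact family of local pictures to a finite list comes from Carleson \cite{Car74}, V\"ais\"al\"a \cite{Vai77} and Tukia--V\"ais\"al\"a \cite{TV81}. Its combination with the finiteness of smooth structures is in the spirit of \cite{GPW90}. That exotic spheres obstruct the smoothing of homeomorphisms is classical \cite{Mun60}.

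\subsection{Main results}
\begin{thm}\label{T:low}
Let $n\in\{2,3\}$, let $\Omega\subset\R^n$ be open and let $f\in W^{k,p}_{loc}(\Omega;\R^n)$ be an $L$-embedding. For every $\eps>0$ there is a $C^\infty$ diffeomorphism $g:\Omega\to f(\Omega)$ such that
\[g-f\in W_0^{k,p}(\Omega;\R^n),\qquad \|g-f\|_{W^{k,p}(\Omega)}+\|g-f\|_{L^\infty(\Omega)}<\eps .\]
Moreover $g=f\circ h$, where $h$ is a $C$-bi-Lipschitz homeomorphism of $\R^n$ equal to the identity outside $\Omega$, and $C=C(n,k,L)$.
\end{thm}

The gradients of the approximating maps stay in a compact set of invertible matrices. Dominated convergence therefore excludes a Lavrentiev gap between smooth and bi-Lipschitz deformations.

\begin{cor}
Let $n\in\{2,3\}$, let $\Omega$ be bounded and let $W$ be any continuous function on the matrices of positive determinant. Set $\mathcal I(u):=\int_\Omega W(Du)+|D^2u|^p$. Every orientation preserving bi-Lipschitz map $f\in W^{2,p}(\Omega;\R^n)$ is a strong limit of diffeomorphisms $g_j\in f+W^{2,p}_0$ with $\mathcal I(g_j)\to\mathcal I(f)$.
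\end{cor}

In higher dimension the answer depends on the exponent.

\begin{thm}\label{T:high}
Let $n\ge5$. The following are equivalent.
\begin{enumerate}
\item For every $L$ and every $L$-embedding $f\in W^{k,p}(Q_1;\R^n)$, there are $L'$ and a sequence of smooth $L'$-embeddings of $Q_1$ converging to $f$ in $W^{k,p}(Q_1)$.
\item Either $m\ge n$, or $\pi_{\ell+1}(\TO)=0$.
\end{enumerate}
If (2) holds, $L'$ depends only on $n,k,L$. If (2) fails, there is a counterexample to (1) that is smooth outside a plane of codimension $\ell+1$.
\end{thm}

For instance, if $k=2$ and $p<\min\{n,12\}$, then (1) holds exactly for
\[p\in[1,2)\cup[3,6)\cup[11,12).\]
If singularities are allowed there is no obstruction. The next statement is the counterpart of the main theorem of \cite{Can20}.

\begin{thm}\label{T:sing}
Let $n\ge5$ and $m<n$. Every $L$-embedding $f\in W^{k,p}(Q_1;\R^n)$ is a strong $W^{k,p}$-limit of $L'$-embeddings, $L'=L'(n,k,L)$, each of which is smooth outside a finite union of planes of dimension $n-\ell-1$. In particular, finitely many point singularities suffice when $n-1\le m<n$.
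\end{thm}

The proof is organized as follows. Section 2 states the topological results that we use. In Section 3 we choose the cubes and show that the number of bad cubes of size $R$ is $o(R^{m-n})$. In Section 4 we replace $f$ by a linear regularization on the good cubes without losing injectivity. In Section 5 we show that, whenever topology allows the bad cubes to be filled smoothly, they can be filled with $|D^jg|\le CR^{1-j}$. Each bad cube then costs $CR^{n-m}$, so their total cost tends to zero. Section 6 assembles these steps. For $n\ge5$ it also shows that every obstruction except the one in $\pi_{\ell+1}(\TO)$ can be removed near the dual skeleton at negligible cost, and that the remaining one does occur.

\section{Basics on Lipschitz embeddings and smooth structures}

\begin{lem}\label{L:basic}
\begin{enumerate}
\item Let $f$ be an $L$-embedding of $\Omega$ and $Q(x,s)\subset\Omega$. Then $f(Q(x,s))\supset Q(f(x),s/L)$, and $|f(y)-f(x)|\ge L^{-1}\min\{|y-x|,s\}$ for every $y\in\Omega$.
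\item Two embeddings of an open cube that agree outside a compact subset have the same image.
\item If a homeomorphism of $\Omega$ is an $L$-embedding and extends continuously by the identity to $\R^n$, the extension is $L$-bi-Lipschitz.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q(f(x),t)$ be the largest cube centred at $f(x)$ inside the open set $f(Q(x,s))$. On it $f^{-1}$ is $L$-Lipschitz. If $Lt<s$, its closure lies in the compact set $f(\Qb(x,Lt))$, which contradicts maximality. This and injectivity give (1). Statement (2) follows from the Jordan--Brouwer theorem. In (3) the extension is a homeomorphism, by invariance of domain. To estimate it, or its inverse, along a segment, split the segment at its first and last points outside $\Omega$.
\end{proof}

By (2), modifying an embedding compactly inside disjoint cubes, by embeddings of those cubes, preserves injectivity and the image. We shall use this without comment.

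The next theorem is due to Sullivan \cite{Sul79}. The quantitative and relative forms are in \cite[\S\S3--4]{TV81}. Part (a) is the Lipschitz version of the deformation theorem of Edwards and Kirby \cite{EK71}.

\begin{thm}\label{T:Sul}
Let $U\subset\R^n$ be open and $Y\subset U$ relatively closed.
\begin{enumerate}
\item[(a)] Let $D\subset U$ be compact and let $Y'$ be a neighbourhood of $Y$. For every $L$ there is $L'$, and then for every $\eps>0$ there is $\delta>0$, with the following property. Let $u$ be an $L$-embedding of $U$ with $|u-\id|\le\delta$ and $u=\id$ on $Y'$. Then there is an isotopy of embeddings $u_t$, with $u_0=u$ and $|u_t-\id|\le\eps$, which is stationary on $Y$ and outside a compact subset of $U$, such that $u_1$ is an $L'$-embedding and $u_1=\id$ on $D$.
\item[(b)] Let $n\ne4$. An embedding of $U$ that is locally bi-Lipschitz near $Y$ is isotopic to a locally bi-Lipschitz embedding, by an isotopy stationary near $Y$.
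\end{enumerate}
\end{thm}

For an embedding $f$ of $U$, let $\Sigma_f$ be the smooth structure on $U$ pulled back by $f$. It is standard on an open set exactly when $f$ is smooth there.

\begin{dfn}
Let $Y\subset U$ be relatively closed, and let $\Sigma_0,\Sigma_1$ be smooth structures on $U$ that agree near $Y$. For $n\ge5$ they are \emph{equivalent rel $Y$} if they are concordant rel $Y$. This means that some smooth structure on $U\times[0,1]$ restricts to them at the two ends and is a product near $Y\times[0,1]$. For $n\le3$ we declare them always equivalent rel $Y$. An embedding $f$ is \emph{smoothable rel $Y$} if it is smooth near $Y$ and $\Sigma_f$ is equivalent rel $Y$ to the standard structure.
\end{dfn}

An isotopy of embeddings $f_t$ that is stationary near $Y$ makes $\Sigma_{f_0}$ and $\Sigma_{f_1}$ equivalent rel $Y$. Indeed, one pulls back the standard structure by $(x,t)\mapsto(f_t(x),t)$.

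\begin{thm}\label{T:KS}
Let $n\ne4$, let $U\subset\R^n$ be open and let $Y\subset U$ be relatively closed.
\begin{enumerate}
\item[(a)] Let $\Sigma$ be equivalent rel $Y$ to the standard structure. Let $D\subset V\subset U$, with $D$ relatively closed and $V$ open. There is a homeomorphism $h$ of $U$, equal to the identity near $Y$ and outside $V$, such that $h^*\Sigma$ is standard near $Y\cup D$ and equivalent rel $Y\cup D$ to the standard structure.
\item[(b)] Let $n\ge5$, let $Y$ be a subpolyhedron and let $\Sigma_0$ be a smooth structure on $U$. The equivalence classes rel $Y$ of structures that agree with $\Sigma_0$ near $Y$ are in bijection with the homotopy classes of maps $(U,Y)\to(\TO,*)$. The bijection sends $\Sigma_0$ to the constant map and is compatible with shrinking $U$ and $Y$.
\end{enumerate}
\end{thm}

For $n\ge5$, part (a) is the local form of ``concordance implies isotopy'' \cite[Essay I, Theorem 4.1]{KS77}. That theorem straightens the concordance near $(Y\cup D)\times[0,1]$, and $h$ is the end of the straightening homeomorphism. Part (b) is \cite[Essay IV, Theorem 10.1]{KS77}. For $n\le3$, part (a) is the relative form of the theorems of Moise and Munkres \cite{Moi52,Mun60}; see \cite{Ham76} and \cite[Essay V, \S5]{KS77}.

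\begin{rem}\label{R:finite}
If $U\setminus Y$ is a finite union of open cells of a cubic grid, there are finitely many classes rel $Y$. For $n\ge5$ this follows from (b), because the groups \eqref{eq:groups} are finite.
\end{rem}

\section{The cubic decompositions}

We need cubes whose size varies from place to place.

\begin{dfn}
A \emph{scale} on an open set $\Omega$ is a $10^{-3}$-Lipschitz function $r:\Omega\to(0,1]$ such that $Q(x,10^3r(x))\subset\Omega$ for every $x$. We denote by $d$ the length distance defined by $|dx|/r(x)$, and set
\[N_t(E):=\{x:d(x,E)<t\},\qquad \Nb_t(E):=\{x:d(x,E)\le t\}.\]
An embedding $F$ is \emph{$M$-regular} on a set if it is smooth near that set and satisfies there
\[|D^jF|\le Mr^{1-j}\qquad(1\le j\le k+1).\]
A \em{$C$-change of variables} \upshape is a homeomorphism $h$ of $\Omega$ which is a $C$-embedding and satisfies $d(h(x),x)\le C$.
\end{dfn}

The function $\log r$ is $10^{-3}$-Lipschitz for $d$. Hence, if $d(x,y)\le100$ or $|x-y|\le100r(x)$,
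\begin{equation}\label{eq:comp}
\tfrac56\le\frac{r(y)}{r(x)}\le\tfrac65,\qquad \tfrac56\,d(x,y)\le\frac{|x-y|}{r(x)}\le\tfrac65\,d(x,y).
\end{equation}
For a $C$-change of variables $h$ and an $L$-embedding $f$ we have $|h-\id|\le C'r$ and $|f\circ h-f|\le C'Lr$. By Lemma \ref{L:basic}(3), $h$ extends by the identity to a $C$-bi-Lipschitz homeomorphism of $\R^n$.

Given a scale, we fix a maximal family of disjoint cubes $Q(x_i,r_i/4)$, where $r_i:=r(x_i)$. The cubes $Q(x_i,\frac35r_i)$ cover $\Omega$. The cubes $Q(x_i,10r_i)$ are locally finite, and can be given $N=N(n)$ colours so that cubes of the same colour are disjoint. The \emph{coordinates of the $i$-th cube} are $(x-x_i)/r_i$. In these coordinates we also divide the values of maps by $r_i$, which preserves bi-Lipschitz constants. We set
\[t_c:=1-\frac{c}{2N}\quad(c=0,\dots,N),\qquad \mu:=\frac1{100N}.\]

To a set $A\subset\Omega$ and an index $i$ we associate a polyhedron $P$. In the coordinates of the $i$-th cube, it is the union of the closed cubes of the grid $\mu\Z^n$ that lie in $\Qb_7$ and meet $A$. Let $P_j$ be its closed $j\mu$-neighbourhood. Only finitely many polyhedra $P$ arise, and by \eqref{eq:comp}
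\begin{equation}\label{eq:poly}
A\cap\Qb_7\subset P,\qquad P_{10}\subset Q_8\cap N_{1/(2N)}(A).
\end{equation}

Now let $f\in W^{k,p}_{loc}(\Omega;\R^n)$ be an $L$-embedding, and put
\[\osc_f(x,t):=\fint_{Q(x,t)}\Big|Df-\fint_{Q(x,t)}Df\Big| .\]
If $Q(y,t')\subset Q(x,t)$, then $\osc_f(y,t')\le2(t/t')^n\osc_f(x,t)$. Given $\theta>0$, we call a point $x$ \emph{good} if $\osc_f(x,50r(x))<\theta$, and \emph{bad} otherwise. Let $B_r$ be the set of points at $d$-distance less than $20$ from the bad points.

\begin{lem}\label{L:count}
For every $\theta>0$ and every compact $K\subset\Omega$,
\[\int_{K\cap B_r}r^{-m}\,dx\to0\qquad\text{as }\sup_Kr\to0 .\]
If $m\ge n$, then $K\cap B_r$ is empty when $\sup_Kr$ is small.
\end{lem}
\begin{proof}
If $x\in B_r$, then $Q(x,100r(x))$ contains $Q(y,50r(y))$ for some bad $y$. So $\osc_f(x,100r(x))\ge c\theta$. Let $B'$ be the union of the cubes $Q(x,100r(x))$ with $x\in K\cap B_r$. If $z$ lies in such a cube, then $\osc_f(z,200r(x))\ge c\theta$. Lebesgue's differentiation theorem gives $|B'|\to0$, which is the claim for $k=1$.

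For $k\ge2$, the Poincar\'e inequality shows that each $x\in B_r$ carries a fixed quantum of energy:
\[r(x)^{m-n}\int_{Q(x,100r(x))}|D^2f|^m\ge c\,\theta^m .\]
If $m\ge n$, this is impossible for $x\in K$ and small $r(x)$. In general we multiply by $r(x)^{-m}$, integrate and use \eqref{eq:comp}. We get $\int_{K\cap B_r}r^{-m}\le C\theta^{-m}\int_{B'}|D^2f|^m\to0$.
\end{proof}

For $n\ge5$ we also need a uniform grid with a well placed $\ell$-skeleton. Let $\mathcal M$ be the uncentred maximal operator over cubes. Let $S$ be the $\ell$-skeleton of a cube, and let $x\in S$ and $t$ be at most half its side. Then $\Hs^\ell(S\cap Q(x,t))\ge t^\ell$. If $k\ge2$ and $v\in W^{2,m}(Q(x,t))$, the Poincar\'e inequality gives $\osc_v(x,t)\le Ct\,\mathcal M(|D^2v|)(y)$ for all $y\in Q(x,t)$. Averaging over $y\in S\cap Q(x,t)$, we obtain
\begin{equation}\label{eq:max}
\osc_v(x,t)^m\le Ct^{m-\ell}\int_{S\cap Q(x,t)}\mathcal M(|D^2v|)^m\,d\Hs^\ell .
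\end{equation}

\begin{lem}\label{L:grid}
Let $m<n$, $\sigma>0$, $\theta>0$, and let $f\in W^{k,p}(Q_{1+3\sigma};\R^n)$ be an $L$-embedding. For small $R$ put $s:=10^{-3}R$. Given $a\in[0,R)^n$, let $X$ be the union of the closed cubes of the grid $a+R\Z^n$ that meet $\Qb_{1+\sigma}$, and let $X^\ell$ be its $\ell$-skeleton. One can choose $a$ and $s_0\in(0,s)$, and divide the cubes of $X$ into good and bad ones, so that:
\begin{enumerate}
\item the number of bad cubes is $o(R^{m-n})$ as $R\to0$;
\item $\osc_f(x,50s)<\theta$ for every $x$ in a good cube;
\item if $\ell\ge2$ and $x\in X^\ell$, then $\osc_f(x,t)<\theta$ for all $t\le50s_0$, and for all $t\le50s$ if $x$ lies in a good cube.
\end{enumerate}
\end{lem}
\begin{proof}
We declare bad every cube that contains a point violating (2). Apply Lemma \ref{L:count} with a scale equal to $s$ near $X$. For such a point $x$ we have $Q(x,s)\subset B_r$, so there are $o(R^{m-n})$ such cubes, uniformly in $a$.

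Let $\ell\ge2$. Then $w:=\mathcal M(|D^2f|)\in L^m(\R^n)$, where $D^2f$ is extended by zero. We also declare bad every cube $K$ whose $\ell$-skeleton satisfies
\[\int_{K^\ell}w^m\,d\Hs^\ell>\kappa R^{\ell-m}.\]
If $\kappa$ is small, \eqref{eq:max} gives (3) on the good cubes.

Let $v_R:=w^m\mathbf 1_{\{w>\gamma/R\}}$. For $\gamma$ small in terms of $\kappa$, each new bad cube has $\int_{K^\ell}v_R\ge\frac12\kappa R^{\ell-m}$. The mean value of $\int_{X^\ell}v_R$ over $a\in[0,R)^n$ is at most $CR^{\ell-n}\int_{\R^n}v_R$. So for some $a$ the number of new bad cubes is at most
\[C\kappa^{-1}R^{m-n}\int_{\R^n}v_R=o(R^{m-n}),\]
and $w^m$ is integrable on $X^\ell$. The existence of $s_0$ follows from \eqref{eq:max} and the absolute continuity of this integral.
\end{proof}

\section{Linear approximation on the good cubes}

Fix $\varrho\in C_c^\infty(Q_1)$ with integral one and vanishing moments of orders $1,\dots,k$. Set $\varrho_t:=t^{-n}\varrho(\cdot/t)$. Given a scale $r$, take a partition of unity $\chi_i\in C_c^\infty(Q(x_i,r_i))$ with $|D^j\chi_i|\le C_jr_i^{-j}$, and define
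\[S_rf:=\sum_i\chi_i\,(f*\varrho_{r_i}).\]

\begin{lem}\label{L:linear}
Let $f\in W^{k,p}_{loc}(\Omega;\R^n)$ be an $L$-embedding.
\begin{enumerate}
\item For compact $K\subset\Omega$, we have $\sum_{j\le k}\int_K|D^j(S_rf-f)|^p\to0$ as $\sup_Kr\to0$.
\item For every $\eta\in(0,\frac1{4L})$ there is $\theta=\theta(n,L,\eta)>0$ with the following property. At every good point $x$ there is a $2L$-bi-Lipschitz affine map $A$ such that
\[|f-A|\le\eta r(x)\ \text{ on }Q(x,50r(x)),\qquad |D^j(S_rf-A)|\le C\eta r(x)^{1-j}\ \text{ on }Q(x,40r(x))\]
for $0\le j\le k+1$, with $C=C(n,k)$.
\end{enumerate}
\end{lem}
\begin{proof}
Convolution with $\varrho_t$ fixes polynomials of degree at most $k$. Subtracting a suitable polynomial on each cube $2Q^i:=Q(x_i,2r_i)$ and using the Poincar\'e inequality, we bound the quantity in (1) by
\[C\sum_{i:\,Q(x_i,r_i)\cap K\neq\emptyset}\ \int_{2Q^i}\Big|D^kf-\fint_{2Q^i}D^kf\Big|^p .\]
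This tends to zero, as one sees by approximating $D^kf$ with continuous functions.

The first bound in (2) follows by rescaling and compactness, since an $L$-Lipschitz map with zero oscillation of the gradient is affine. By Lemma \ref{L:basic}(1), the linear part of $A$ stretches each vector by a factor between $L^{-1}-2\eta$ and $L+2\eta$. The second bound follows from $S_rf-A=S_r(f-A)$.
\end{proof}

\begin{rem}\label{R:inj}
Let $f$ be an $L$-embedding of $\Omega$, and let $\phi$ be defined on $W\subset\Omega$ with $|\phi-f|\le r/(4L)$. If $\phi$ is injective on each set $W\cap Q(x,r(x))$, $x\in W$, then $\phi$ is injective. Indeed, if $\phi(x)=\phi(y)$ and $r(y)\le r(x)$, Lemma \ref{L:basic}(1) gives $|x-y|\le r(x)/2$.
\end{rem}

The next lemma joins such a map to $f$.

\begin{lem}\label{L:glue}
For every $L$ there are $\eta_0>0$ and $C$, depending only on $n$ and $L$, with the following property. Let $r$ be a scale on $\Omega$, let $f$ be an $L$-embedding of $\Omega$, and let $Z\subset E\subset\Omega$. Let $\phi$ be an $L$-embedding of $N_{20}(E)$ with $|\phi-f|\le\eta_0r$ and $\phi=f$ on $N_1(Z)$. Then there is a $C$-change of variables $h$ with
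\[f\circ h=\phi\qquad\text{on }N_{1/2}(E),\]
and $h$ is isotopic to the identity by an isotopy stationary on $N_{1/2}(Z)$.
\end{lem}
\begin{proof}
By Lemma \ref{L:basic}(1), $\psi:=f^{-1}\circ\phi$ is a well defined $L^2$-embedding with $|\psi-\id|\le L\eta_0r$. Let $I$ be the set of indices such that $Q(x_i,r_i)$ meets $E$. For $i\in I$ we have $Q(x_i,10r_i)\subset N_{20}(E)$. Let $E_c$ be the union of $Z$ and of the cubes $Q(x_i,r_i)$, $i\in I$, of colour at most $c$. Starting from $h_0=\id$, we construct homeomorphisms $h_c$ of $\Omega$ such that
\[h_c\text{ is an $L_c$-embedding},\qquad |h_c-\id|\le\eps_cr,\qquad h_c=\psi\ \text{ on }N_{t_c}(E_c).\]

Let $i\in I$ have colour $c+1$, and let $P$ be the polyhedron associated with $N_{t_{c+1}}(E_c)$. We work in the coordinates of the $i$-th cube. The map $u:=\psi^{-1}\circ h_c$ is an $L^2L_c$-embedding of $Q_5$, within $CL^2(\eps_c+L\eta_0)$ of the identity. By \eqref{eq:poly} it is the identity on $P_1\cap Q_5$. Apply Theorem \ref{T:Sul}(a) with
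\[U=Q_5,\qquad D=\Qb_3,\qquad Y=P\cap Q_5,\qquad Y'=P_1\cap Q_5 .\]
The isotopy $\psi\circ u_t$ deforms $h_c$ to a map equal to $\psi$ on $\Qb_3$, and is stationary on $N_{t_{c+1}}(E_c)$. We do this simultaneously in all these cubes, and call the result $h_{c+1}$. Since $N_1(Q(x_i,r_i))\subset Q(x_i,3r_i)$, we have $h_{c+1}=\psi$ on $N_{t_{c+1}}(E_{c+1})$.

There are finitely many $P$, so $L_{c+1}$ depends only on $n,L,L_c$. Also, $\eps_{c+1}$ is as small as we please if $\eps_c$ and $\eta_0$ are small. We therefore fix $L_0,\dots,L_N$ first, then $\eps_N=1,\eps_{N-1},\dots,\eps_0$, and $\eta_0$ last. The map $h:=h_N$ has the required properties.
\end{proof}

\begin{cor}\label{C:good}
There are $\theta$ and $C$, depending only on $n,k,L$, with the following property. Let $f\in W^{k,p}_{loc}(\Omega;\R^n)$ be an $L$-embedding, let $r$ be a scale, and let $E$ be a set of good points. Then there is a $C$-change of variables $h$ such that $F:=f\circ h$ equals $S_rf$ on $N_{1/2}(E)$ and is $C$-regular there.
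\end{cor}
\begin{proof}
Take $\eta$ small in Lemma \ref{L:linear}(2). Then $S_rf$ is smooth and $3L$-bi-Lipschitz on $Q(x,40r(x))$ for each $x\in E$, and it is within $C\eta r$ of $f$ there. By \eqref{eq:comp} and Remark \ref{R:inj}, it is a $C$-regular $3L$-embedding of $N_{20}(E)$. Apply Lemma \ref{L:glue} with $3L$ in place of $L$ and $Z=\emptyset$.
\end{proof}

\section{Smoothing with uniform bounds on the bad cubes}

Smoothing theory provides diffeomorphisms with no bound on their derivatives. We now show that scale invariant bounds can always be added.

\begin{prop}\label{P:bad}
Let $n\ne4$. For all $L,M$ there is $C=C(n,k,L,M)$ with the following property. Let $r$ be a scale on $\Omega$ and let $Y\subset\Omega$ be relatively closed. Let $F$ be an $L$-embedding of $\Omega$ that is $M$-regular on $Y$ and smoothable rel $Y$. Then there is a $C$-change of variables $h$, equal to the identity outside $N_{20}(\Omega\setminus Y)$, such that $F\circ h$ is $C$-regular on all of $\Omega$.
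\end{prop}

\begin{proof}
Let $G_0:=\{x:d(x,\Omega\setminus Y)\ge2\}$, so that $\Nb_1(G_0)\subset Y$. Let $I$ be the set of indices such that $Q(x_i,r_i)\not\subset G_0$. Let $G_c$ be the union of $G_0$ and of the cubes $\Qb(x_i,r_i)$, $i\in I$, of colour at most $c$. Then $G_N=\Omega$. Starting from $F_0=F$, we construct embeddings $F_c$ such that
\begin{equation}\label{eq:ind}
F_c\text{ is an $L_c$-embedding, $M_c$-regular on $\Nb_{t_c}(G_c)$, and smoothable rel this set.}
\end{equation}
The constants will depend only on $n,k,L,M$. The map $F_{c+1}$ will differ from $F_c$ only in the cubes $\Qb(x_i,8r_i)$, with $i\in I$ of colour $c+1$. These cubes lie in $N_{20}(\Omega\setminus Y)$, so $h:=F^{-1}\circ F_N$ will prove the proposition.

Assume \eqref{eq:ind} and put $A:=\Nb_{t_{c+1}}(G_c)$. In the rest of the proof, $i$ ranges over the indices of $I$ of colour $c+1$. Let $P=P^i$ be the polyhedron associated with $A$. Let $\Phi$ be the map $F_c$ in the coordinates of the $i$-th cube, translated so that $\Phi(0)=0$.

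By \eqref{eq:poly}, the pair $(P,\Phi)$ belongs to the following set $\mathcal K$. Its elements are the pairs in which $P$ is one of our finitely many polyhedra and $\Phi$ is an $L_c$-embedding of $Q_{10}$ that fixes $0$, is smooth near $P_{10}$, and has derivatives of orders $1,\dots,k+1$ bounded by $2^kM_c$ on $P_{10}$. The set $\mathcal K$ does not depend on $\Omega$, $r$, $Y$ or $F$.

Let $\delta>0$ be small, depending only on $n,L_c$. By the Arzel\`a--Ascoli theorem there is a finite set $\mathcal K_0\subset\mathcal K$ of \emph{models} such that every $(P,\Phi)\in\mathcal K$ has a model $(P,\Phi_0)$ with
\[\sup_{Q_9}|\Phi-\Phi_0|+\sup_{P_9}|D\Phi-D\Phi_0|\le\delta .\]
We choose a model for each $i$, and perform the next three steps in all these cubes at once.

\smallskip\noindent\emph{Step 1. Matching the model where the map is already smooth.}
For each $P$ fix a smooth cut-off function $\chi$, equal to $1$ on $P_7$ and supported in the interior of $P_9$. Set
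\[\Phi_1:=\Phi+\chi(\Phi_0-\Phi).\]
The added term has Lipschitz constant at most $C\delta$. By Lemma \ref{L:basic}(1), $|\Phi(y)-\Phi(z)|\ge|y-z|/(10L_c)$ for $y\in Q_8$ and $z\in Q_{10}$. So, for small $\delta$, the map $\Phi_1$ is a $2L_c$-embedding. It is smooth near $P_{10}$, with derivatives bounded there in terms of $n,k,M_c$.

The maps $\Phi$ and $\Phi_1$ differ only in an open set where both are smooth. Hence $\Sigma_{\Phi_1}=\Sigma_\Phi$. Thus the modified map on $\Omega$ still satisfies \eqref{eq:ind}, with larger constants.

\smallskip\noindent\emph{Step 2. Matching the model on the whole cube.}
The map $u:=\Phi_0^{-1}\circ\Phi_1$ is a $2L_c^2$-embedding of $Q_5$. It is within $L_c\delta$ of the identity, and equal to it on $P_7\cap Q_5$. Apply Theorem \ref{T:Sul}(a) with $D=\Qb_4$ and with the closed set $P_6\cap Q_5$. The isotopy $\Phi_0\circ u_t$ is supported in $Q_5$ and stationary on $P_6$. It deforms $\Phi_1$ to an embedding $\Phi_2$ with controlled local bi-Lipschitz constant, such that
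\[\Phi_2=\Phi_0\qquad\text{on }\Qb_4 .\]
Let $F'$ be the resulting map on $\Omega$, and let
\[Y':=A\cup\bigcup_iP^i_5\subset\Nb_{t_c}(G_c).\]
The isotopy is stationary near $Y'$, so $F'$ is smoothable rel $Y'$.

\smallskip\noindent\emph{Step 3. Smoothing from a finite list.}
For a model $(P,\Phi_0)$, let $\mathcal E$ be the set of embeddings of $Q_{10}$ that are smooth near $\Qb_3$ and agree with $\Phi_0$ near $P_5\cup(Q_{10}\setminus Q_4)$. The structures $\Sigma_\Psi$, $\Psi\in\mathcal E$, all agree near
\[Z:=\Qb_3\cup P_5\cup(Q_{10}\setminus Q_4).\]
By Remark \ref{R:finite} they fall into finitely many classes rel $Z$. By Theorem \ref{T:Sul}(b), each of these classes is represented by a locally bi-Lipschitz element of $\mathcal E$. Fix one such representative for each class and each model. This is a finite list. Hence its members have uniformly bounded local bi-Lipschitz constants, and uniformly bounded derivatives up to order $k+1$ on $\Qb_3$.

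Now apply Theorem \ref{T:KS}(a) to $\Sigma_{F'}$ on $\Omega$, with the closed set $Y'$ and with
\[D:=\bigcup_i\Qb(x_i,3r_i),\qquad V:=\bigcup_iQ(x_i,\tfrac72r_i).\]
We obtain an embedding $F''$ that equals $F'$ near $Y'$ and outside $V$, and is smoothable rel $Y'\cup D$. In the coordinates of the $i$-th cube, $F''$ agrees on $Q_4$ with an element of $\mathcal E$. We replace it on $Q_4$ by the representative of its class, and call the result $F_{c+1}$.

For $n\ge5$, the concordances rel $Z$ in the various cubes are products near $\partial Q_4$ and near $Y'\cup D$. They therefore patch to a concordance rel $Y'\cup D$. So in all cases $F_{c+1}$ is smoothable rel $Y'\cup D$.

The local bi-Lipschitz constant of $F_{c+1}$ is controlled by Step 2 and by the finite list. Its derivatives are controlled on $D$ by the finite list. They are controlled on $A$ by Step 1, since Steps 2 and 3 change nothing near $A$. Finally, $\Nb_{t_{c+1}}(G_{c+1})\subset A\cup D$. This proves \eqref{eq:ind} for $c+1$.
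\end{proof}

\section{Proofs of the main results}

In Sections 6.1 and 6.2, $\theta$ is the constant of Corollary \ref{C:good}.

\subsection{Dimensions two and three}
\begin{proof}[Proof of Theorem \ref{T:low}]
Let $r$ be a scale and let $E$ be the set of all good points. Corollary \ref{C:good} gives a map $F$ that is $C$-regular on the relative closure $Y$ of $E$. Since $n\le3$, it is smoothable rel $Y$. Proposition \ref{P:bad} then gives a $C$-regular embedding $g=f\circ h$, where $h$ is a $C$-change of variables, with $g=S_rf$ outside $B_r$.

On $B_r$ we use $|g-f|\le Cr$ and $|D^jg|^p\le Cr^{-m}$ for $1\le j\le k$. For every compact $K\subset\Omega$ we get
\begin{equation}\label{eq:final}
\sum_{j=0}^k\int_K|D^j(g-f)|^p\le\sum_{j=0}^k\int_K|D^j(S_rf-f)|^p+C\int_{K\cap B_r}\Big(r^{-m}+\sum_{j=1}^k|D^jf|^p\Big).
\end{equation}
Since $r\le1$, we have $|K\cap B_r|\le\int_{K\cap B_r}r^{-m}$. By Lemmas \ref{L:count} and \ref{L:linear}(1), the right-hand side of \eqref{eq:final} tends to zero with $\sup_Kr$.

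Take a locally finite partition of unity $\zeta_l\in C_c^\infty(\Omega)$, $l\ge1$. There are $\delta_l>0$ such that
\[\|\zeta_l(g-f)\|_{W^{k,p}}<2^{-l-1}\eps\qquad\text{whenever }r\le\delta_l\text{ on }\operatorname{supp}\zeta_l .\]
A scale meeting all these conditions exists. Indeed, any positive continuous function on $\Omega$ has a positive $10^{-3}$-Lipschitz minorant. Summing over $l$ gives $g-f\in W^{k,p}_0$ and $\|g-f\|_{W^{k,p}}<\eps/2$. We may also make $\sup r$ so small that $|g-f|<\eps/2$.
\end{proof}

\begin{rem}\label{R:vmo}
If $m\ge n$, all points are good for a small enough scale, by Lemma \ref{L:count}. Then Corollary \ref{C:good} alone gives $g=S_rf$. So in this case the conclusion of Theorem \ref{T:low} holds in every dimension.
\end{rem}

\subsection{Approximation in dimension $n\ge5$}
By Remark \ref{R:vmo} we may assume $m<n$. Replacing $f$ by $\lambda^{-1}f(\lambda\,\cdot)$ with $\lambda<1$ close to $1$, we may also assume that $f\in W^{k,p}(\Omega;\R^n)$ is an $L$-embedding of $\Omega:=Q_{1+3\sigma}$. We take the grid of Lemma \ref{L:grid}, with $R<\sigma/10$.

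Let $\mathcal B$ be the union of the bad cubes. Let $G$ be the union of the cubes of $X$ at distance at least $2R$ from $\mathcal B$. Only $o(R^{m-n})$ cubes of $X$ are not in $G$. Consider the scale
\[\rho(x):=\min\{s,\ s_0+10^{-3}\dist(x,\mathcal B),\ 10^{-3}\dist(x,\partial\Omega)\}.\]
It equals $s_0$ on $\mathcal B$, and $s$ on the $R$-neighbourhood of $G$. By Lemma \ref{L:grid}, the points of $G$ are good for $\rho$, and so are those of $X^\ell$ if $\ell\ge2$. Corollary \ref{C:good} gives a $C$-embedding $F$ of $\Omega$, with $|F-f|\le CR$, such that
\begin{equation}\label{eq:F}
\begin{gathered}
F=f*\varrho_s\ \text{ near }G,\qquad |D^jF|\le Cs^{1-j}\ \text{ on }G\quad(1\le j\le k+1),\\
F\text{ is smooth near }G\text{, and near }X^\ell\text{ if }\ell\ge2 .
\end{gathered}
\end{equation}

Let $T$ be the dual skeleton of dimension $n-\ell-1$. It consists of the points for which at least $\ell+1$ of the coordinates $x_j$ lie in $a_j+R(\Z+\frac12)$. Identify a cube of the grid with $[-1,1]^n$, and let $\delta(y)$ be the $(\ell+1)$-st smallest of the numbers $|y_j|$. This is proportional to $\dist(y,T)$. Move each coordinate $y_j$ linearly to $\max\{-1,\min\{1,y_j/\delta(y)\}\}$. This defines the \emph{radial retraction}, a deformation retraction of $X\setminus T$ onto $X^\ell$. It preserves each cube and does not decrease the distance to $T$.

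Since $T$ has codimension $\ell+1>m$, every cube $K$ of the grid satisfies
\begin{equation}\label{eq:dual}
\int_{K\cap\{\dist(\cdot,T)<t\}}\dist(x,T)^{-m}\,dx\le CR^{n-\ell-1}t^{\ell+1-m}\qquad(0<t\le R).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:high}, (2)$\Rightarrow$(1)]
For $0<\tau<R/4$ let $T_\tau:=\{\dist(\cdot,T)<\tau\}$ and $Y:=G\setminus T_\tau$. We claim that $F$ is smoothable rel $Y$.

Suppose first that $\ell\ge2$. The polyhedron $Y^+:=Y\cup X^\ell$ deformation retracts onto $X^\ell$. Since $X$ is a box, $X^\ell$ is homotopy equivalent to a wedge of $\ell$-spheres. Since $\Omega$ is contractible, $\Omega/Y^+$ is homotopy equivalent to the suspension of $X^\ell$, which is a wedge of $(\ell+1)$-spheres. As $\pi_{\ell+1}(\TO)=0$, Theorem \ref{T:KS}(b) shows that $F$ is smoothable rel $Y^+$, hence rel $Y$.

If $\ell\le1$, then $Y$ deformation retracts onto $G\cap X^\ell$. So $\Omega/Y$ has the homotopy type of a complex of dimension at most two. The claim follows again, because $\TO$ is $2$-connected.

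Now take the scale
\[r(x):=10^{-3}\min\{R,\ \tau+\dist(x,T),\ \dist(x,\partial\Omega)\}.\]
Since $r\le s$, the map $F$ is $C$-regular on $Y$ for this scale. Proposition \ref{P:bad} gives a $C$-regular $C$-embedding $g$ of $\Omega$, with $C=C(n,k,L)$. It satisfies $|g-f|\le CR$, and $g=f*\varrho_s$ outside $B:=N_{20}(\Omega\setminus Y)$.

By \eqref{eq:comp}, the set $B\cap Q_1$ is covered by $T_{2\tau}$ and by the cubes of $X$ that touch a cube not in $G$. Hence \eqref{eq:dual} gives
\[\int_{B\cap Q_1}r^{-m}\le o(R^{m-n})\,R^{n-m}+CR^{-\ell-1}\tau^{\ell+1-m}.\]
Choose $\tau=\tau(R)$ so that the last term is at most $R$. As in \eqref{eq:final}, we conclude that $g\to f$ in $W^{k,p}(Q_1)$ as $R\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sing}]
If $\ell\le1$, the previous proof gives smooth approximations. Let $\ell\ge2$, let $X'$ be the open $R/4$-neighbourhood of $X$, and put
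\[\Omega':=X'\setminus T,\qquad Y:=G\setminus T,\qquad r:=10^{-3}\min\{R,\dist(\cdot,\partial\Omega')\}.\]
Both $\Omega'$ and $Y\cup X^\ell$ deformation retract onto $X^\ell$. So, by \eqref{eq:F} and Theorem \ref{T:KS}(b), the restriction of $F$ to $\Omega'$ is smoothable rel $Y$.

Apply Proposition \ref{P:bad} in $\Omega'$, and extend $h$ by the identity. On $Q_1$, the $C$-embedding $g=F\circ h$ is smooth off $T$ and satisfies $|D^jg|\le C\dist(\cdot,T)^{1-j}$. These derivatives are in $L^p$ for $j\le k$, by \eqref{eq:dual}. Since $T$ is closed and $\Hs^{n-1}(T)=0$, it follows that $g\in W^{k,p}(Q_1)$. Finally, $g=f*\varrho_s$ outside $o(R^{m-n})$ cubes of the grid, and $\int_Kr^{-m}\le CR^{n-m}$ on each of them. So $g\to f$ as before.
\end{proof}

\subsection{A map that cannot be approximated}
\begin{proof}[Proof of Theorem \ref{T:high}, (1)$\Rightarrow$(2)]
Assume that $m<n$ and $\pi_{\ell+1}(\TO)\neq0$. Then $\ell\ge2$ and $k\ge2$. Write $x=(x',x'')\in\R^{\ell+1}\times\R^{n-\ell-1}$, and put
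\[T:=\{x'=0\},\qquad Z_t:=\{|x'|\ge t\}.\]
By scaling, it is enough to give a counterexample on $Q_9$.

\smallskip\noindent\emph{Step 1. Construction.}
The quotient $\R^n/Z_1$ is homotopy equivalent to $S^{\ell+1}$. By Theorem \ref{T:KS}(b), there is a smooth structure $\Sigma$ on $\R^n$ that is standard near $Z_1$ and is not equivalent rel $Z_1$ to the standard one. It is equivalent to the standard one rel $\emptyset$, since $\R^n$ is contractible. So Theorem \ref{T:KS}(a), with $D=V=\R^n$, gives $\Sigma=\Sigma_\Phi$ for some homeomorphism $\Phi$ of $\R^n$.

By Theorem \ref{T:Sul}(b), we may replace $\Phi$ by a locally bi-Lipschitz embedding that is smooth near $Z_1$ and is not smoothable rel $Z_1$. Let
\[\Omega:=\{0<|x'|<2,\ |x''|<10\},\qquad Y:=\Omega\cap Z_1,\qquad r:=10^{-3}\dist(\cdot,\partial\Omega).\]
The set $Y$ is a deformation retract of $\Omega$, so $\Phi|_\Omega$ is smoothable rel $Y$. By compactness of $\overline\Omega$, the other hypotheses of Proposition \ref{P:bad} hold for some $L,M$.

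Let $h$ be the resulting change of variables, extended by the identity, and put $f:=\Phi\circ h$. The map $h$ is supported in the convex set $\{|x'|\le\frac32,\ |x''|\le10\}$. Hence the Alexander isotopy $th(\cdot/t)$ joins it to the identity and is stationary near $Z_2$. Therefore $\Sigma_f$ has a nontrivial class rel $Z_2$.

On $Q_9$, the map $f$ is an $L$-embedding for some $L$. It is smooth off $T$, with $|D^jf|\le C|x'|^{1-j}$ for $1\le j\le k$. Since $m<\ell+1$, we get $f\in W^{k,p}(Q_9)$.

For $3<t<4$ and $|y|<1$, let $S_{t,y}:=\{|x'|=t,\ x''=y\}$. The inclusion $(Q_6,S_{t,y})\subset(\R^n,Z_2)$ is a homotopy equivalence of pairs. By Theorem \ref{T:KS}(b),
\begin{equation}\label{eq:nontriv}
f|_{Q_6}\text{ is not smoothable rel }S_{t,y}.
\end{equation}

\smallskip\noindent\emph{Step 2. A sphere of good points.}
Suppose that smooth $L'$-embeddings $g_j$ converge to $f$ in $W^{k,p}(Q_9)$. Increasing $L$, we may take $L'=L$. Then $g_j\to f$ uniformly, and
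\[w_j:=\mathcal M\big(\mathbf 1_{Q_9}|D^2(g_j-f)|\big)\to0\qquad\text{in }L^m .\]
By Fubini's theorem, along a subsequence there is $S=S_{t,y}$ with $\int_Sw_j^m\,d\Hs^\ell\to0$. The map $f$ is smooth near $Z_2\cap Q_9$. So \eqref{eq:max}, applied to $g_j-f$, gives
\begin{equation}\label{eq:sphere}
\osc_{g_j}(x,t')\le Ct'+o(1)\qquad\text{as }j\to\infty,\text{ uniformly in }x\in S,\ t'\le1 .
\end{equation}

We choose, in this order, a small $\eta>0$, a small $s>0$, a large $j$ and a small $s_1\in(0,s/100)$. Write $g:=g_j$ and $\Delta(x):=\dist(x,S)$. On $Q_8$ we use the scale
\[r(x):=\min\{s,\ s_1+10^{-3}\Delta(x),\ 10^{-3}\dist(x,\partial Q_8)\}.\]
Let $\Delta(x)\le2\cdot10^4s$. Then $Q(x,50r(x))$ lies in a cube centred on $S$ of radius $Cr(x)$. By \eqref{eq:sphere}, if $s$ is small and $j$ is large, $x$ is good for $g$ with the constant $\theta(n,L,\eta)$ of Lemma \ref{L:linear}(2). This holds whatever $s_1$ is. We denote by $A_x$ the affine map given by that lemma.

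\smallskip\noindent\emph{Step 3. Interpolation between $g$ and $f$.}
Choose a smooth partition of unity $\zeta_1+\zeta_2+\zeta_3=1$ on $Q_7$, with $|D\zeta_i|\le C/r$, such that
\begin{gather*}
\zeta_1=1\ \text{ where }\Delta\le10^3s_1,\qquad \zeta_1=0\ \text{ where }\Delta\ge10^4s_1,\\
\zeta_3=0\ \text{ where }\Delta\le10^3s,\qquad \zeta_3=1\ \text{ where }\Delta\ge10^4s .
\end{gather*}
Define
\[\phi:=\zeta_1g+\zeta_2S_rg+\zeta_3f .\]
We claim that, whenever $\Delta(x)\le2\cdot10^4s$,
\begin{equation}\label{eq:phi}
|\phi-A_x|+r(x)|D\phi-DA_x|\le C\eta r(x)\qquad\text{on }Q(x,r(x)).
\end{equation}
It suffices to prove this bound for each of $g$, $S_rg$ and $f$, whenever the corresponding $\zeta_i$ does not vanish identically on $Q(x,r(x))$.

For $S_rg$ it is Lemma \ref{L:linear}(2). In the case of $g$ we have $r(x)\le Cs_1$. Since $g$ is smooth, $|D^2g|\le\eta/r(x)$ on the cube if $s_1$ is small. The bound then follows by interpolation with $|g-A_x|\le\eta r(x)$. In the case of $f$, the number $r(x)$ is comparable to $s$. We have $|D^2f|\le\eta/s$ on the cube if $s$ is small, and $|f-g|\le\eta s$ on $Q_7$ if $j$ is large. So the same interpolation applies. This proves \eqref{eq:phi}.

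At all other points $x\in Q_7$ we have $\phi=f$ on $Q(x,r(x))\cap Q_7$. Thus $|\phi-g|\le C\eta r$ on $Q_7$. For small $\eta$, \eqref{eq:phi} and Remark \ref{R:inj} show that $\phi$ is a $3L$-embedding of $Q_7$. It differs from $f$ only in a region where both maps are smooth. Hence
\[\Sigma_\phi=\Sigma_f\qquad\text{on }Q_7 .\]

On the other hand, $\phi=g$ on $N_1(S)$, and $N_{20}(\Qb_6)\subset Q_7$. Apply Lemma \ref{L:glue} to $g$ and $\phi$, with $3L$ in place of $L$, $E=\Qb_6$ and $Z=S$. It gives an isotopy of embeddings of $Q_6$ from $g$ to $\phi$ that is stationary near $S$. So on $Q_6$ the structure $\Sigma_f=\Sigma_\phi$ is equivalent rel $S$ to $\Sigma_g$, which is standard. This contradicts \eqref{eq:nontriv}.
\end{proof}

\end{document}
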